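\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Inelastic collisions for ZK]{Inelasticity of solitary wave collisions for the 2D and 3D quadratic Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the Zakharov-Kuznetsov equation
$$
\partial_t u+\partial_x\Delta u+\partial_x u^2=0
$$
on $\R^2$ and $\R^3$ that become, as $t\to-\infty$, a pure sum of $N\geq2$ solitary waves with distinct speeds. We prove that the ensuing collision is always inelastic, whatever the number of waves, their speeds and their impact parameters. More precisely, such a solution never decays exponentially as $x\to-\infty$, and for every $\beta>0$ its mass in the region $x<\beta t$ fails to vanish as $t\to+\infty$.
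\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the quadratic Zakharov-Kuznetsov equation
$$
\text{(ZK)}\qquad\qquad \partial_t u+\partial_x\Delta u+\partial_x u^2=0,\qquad\qquad
$$
for a real function of $\bx=(x,y)\in\R\times\R^{d-1}$ and $t\in\R$, with $d=2$ or $d=3$. It was introduced in \cite{ZK} as a model of ion-acoustic waves in a magnetized plasma. For $d=1$ it is the Korteweg-de Vries (KdV) equation. The mass and the energy
$$
M(u)=\int u^2\,d\bx,\qquad E(u)=\frac12\int|\nabla u|^2\,d\bx-\frac13\int u^3\,d\bx
$$
are conserved, and together they bound the $H^1$ norm. The Cauchy problem is globally well-posed in $H^s$ for every integer $s\geq1$. This is due to Faminskii \cite{Fam} for $d=2$, and to Molinet \& Pilod \cite{MP} and Herr \& Kinoshita \cite{HK} for $d=3$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$, and let $\bi$ be the unit vector of the $x$-axis. The solitary waves of (ZK) are
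$$
Q_c(\bx-\mathbf a-ct\,\bi),\qquad Q_c(\bx)=c\,Q(\sqrt c\,\bx),\qquad c>0,\quad \mathbf a\in\R^d .
$$
De Bouard \cite{deB} proved that they are orbitally stable. Their asymptotic stability was obtained by C\^ote, Mu\~noz, Pilod \& Simpson \cite{CMPS} for $d=2$ and by Farah, Holmer, Roudenko \& Yang \cite{FHRY} for $d=3$; see \cite{HR} for recent work on the spectral condition behind such results. Pilod \& Valet \cite{PV1} extended asymptotic stability to well-ordered sums, in which the waves move apart.

We consider waves that move toward each other. Given speeds $0<c_1<\dots<c_N$ and points $\mathbf a_1,\dots,\mathbf a_N\in\R^d$, Valet \cite{Va} showed that there is a unique solution with
\begin{equation}\label{E:ingoing}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{k=1}^NQ_{c_k}(\,\cdot-\mathbf a_k-c_kt\,\bi)\Big\|_{H^1}=0 .
\end{equation}
The collision is \emph{elastic} if $u$ is again a pure sum of solitary waves as $t\to+\infty$. For KdV every collision is elastic. For a non-integrable equation one expects the opposite, but the known proofs restrict the parameters. For the quartic KdV equation, Martel \& Merle proved inelasticity when the two speeds are very different \cite{MM1} or nearly equal \cite{MM2}. In \cite{MM3} they treated an explicit range of speeds, which for $N=2$ is $\frac34<c_1/c_2<1$. Mu\~noz \cite{Mu} treated other nonlinearities with small solitons, and \cite{MM4} concerns the 5D energy-critical wave equation. For (ZK), radiation is seen in simulations of collisions \cite{ITK,KRS}. Pilod \& Valet \cite{PV2} described, for all times, the collision of two nearly equal waves, with an upper bound on the error. To our knowledge, no collision for (ZK) has been proved to be inelastic. We show that all of them are.

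\begin{theorem}[main theorem]\label{T:main}
Let $d\in\{2,3\}$, $N\geq2$, $0<c_1<\dots<c_N$ and $\mathbf a_1,\dots,\mathbf a_N\in\R^d$. The solution $u$ of (ZK) satisfying \eqref{E:ingoing} has the following properties.
\begin{enumerate}
\item (no exponential decay on the left) For all $t\in\R$ and $b>0$,
$$
\int e^{-2bx}u^2(\bx,t)\,d\bx=\infty .
$$
\item (radiation) For every $\beta>0$,
$$
\limsup_{t\to+\infty}\|u(t)\|_{L^2(x<\beta t)}>0 .
$$
\item (inelasticity) There is no finite family of speeds $c_k^+>0$ and paths $\mathbf b_k(t)$, with $\liminf_{t\to+\infty}t^{-1}\mathbf b_k(t)\cdot\bi>0$, such that
$$
\lim_{t\to+\infty}\Big\|u(t)-\sum_kQ_{c_k^+}(\,\cdot-\mathbf b_k(t))\Big\|_{L^2}=0 .
$$
\end{enumerate}
\end{theorem}

Part (3) allows any number of outgoing waves, with any speeds. It therefore also excludes mergers and splittings without radiation. The theorem gives no quantitative lower bound on the radiated mass.

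\begin{corollary}\label{C:main}
\begin{enumerate}
\item (loss of mass) Let $u$ be as in Theorem \ref{T:main}. Suppose that, for some $\beta>0$ and some finite family of waves, as $t\to+\infty$,
$$
\Big\|u(t)-\sum_kQ_{c_k^+}(\,\cdot-\mathbf b_k(t))\Big\|_{L^2(x>\beta t)}\to0,
$$
where $\mathbf b_k\cdot\bi-\beta t\to+\infty$ and $|\mathbf b_k-\mathbf b_l|\to\infty$ for $k\neq l$. Then
$$
\sum_k(c_k^+)^{2-d/2}<\sum_{k=1}^Nc_k^{2-d/2}.
$$
\item (localized data) If $u_0\in H^1$ and $e^{bx}u_0\in L^2$ for some $b>0$, then the solution with data $u_0$ does not satisfy the analogue of \eqref{E:ingoing} as $t\to+\infty$ for any $N\geq2$ waves with distinct speeds.
\end{enumerate}
\end{corollary}

The proof adapts the rigidity scheme that \cite{FHRY} uses for a single wave. That scheme, which goes back to work on KdV (see \cite{LM}), has three steps. Monotonicity shows that a solution without radiation decays exponentially in space. Spatial decay, through a virial identity, controls the high frequencies. The normalized remainder then converges to a decaying solution of a linear problem, which a Liouville theorem excludes.

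In our setting the linear problem is one of scattering. Long before the collision, the tail of a slower wave reaches a faster one as an incident wave $e^{\sigma t+\kappa x}$. At a large transverse frequency $\eta$, the scattered wave decays to the left only at a rate of about $\sigma/|\eta|^2$. Exponential decay therefore forces the scattering amplitude to vanish for all large $\eta$. This amplitude continues analytically along a complex curve, and on that curve the tail of $Q$ produces a pole. So it cannot vanish identically. The argument needs a transverse variable, as it must in view of KdV. It uses neither a description of the collision itself nor a numerical computation.

Several other ideas are borrowed. Playing the tail of a multi-soliton against the decay given by monotonicity is the strategy of \cite{MM3}. Exponentially weighted spaces for KdV come from Kato \cite{Ka} and Pego \& Weinstein \cite{PW}. The Green operator in \S\ref{S:resolvent} is modeled on Faddeev's \cite{Fad}. The vanishing of a Fourier transform on a characteristic variety is the mechanism of Rellich-type theorems \cite{Ho}, and it is used in \cite{BPS} to prove that certain potentials always scatter. The pole is a complex three-wave resonance, in the spirit of the integrability test of Zakharov \& Schulman \cite{ZS}.

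In \S\ref{S:outline} we reduce the theorem to three propositions and state the supporting lemmas. Their proofs occupy \S\ref{S:review}--\S\ref{S:liouville}.

\section{Outline of the paper}\label{S:outline}

\begin{definition}[decay on the left]
For $b\geq0$, let $X_b$ be the space with norm $\|f\|_{X_b}=\|e^{-bx}f\|_{L^2}$. Thus $X_0=L^2$.
\end{definition}

\begin{proposition}[no radiation implies exponential decay]\label{P:decay}
Let $u\in C([0,\infty);H^4)$ solve (ZK). Suppose that $\|u(t)\|_{L^2(x<\beta t)}\to0$ as $t\to+\infty$, for some $\beta>0$. Then $u(0)\in X_b$ for some $b>0$.
\end{proposition}

The proof, in \S\ref{S:monotonicity}, is a monotonicity argument of the usual kind.

\begin{proposition}[construction of a decaying linear profile]\label{P:profile}
Let $u$ satisfy \eqref{E:ingoing} with $N\geq2$, and suppose that $u(0)\in X_{b_0}$ for some $b_0>0$. Then there are $\kappa\in(0,1)$, $b'>0$ and $A\in X_0\cap X_{b'}$ such that
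\begin{equation}\label{E:A}
\sigma A+\partial_x(\Delta A-A+F)=0,\qquad F=2Q\,(A+e^{\kappa x}),\qquad \sigma=\kappa(1-\kappa^2).
\end{equation}
\end{proposition}

\begin{proposition}[linear Liouville property]\label{P:liouville}
Let $d\in\{2,3\}$, $\kappa\in(0,1)$ and $b'>0$. Then \eqref{E:A} has no solution in $X_0\cap X_{b'}$.
\end{proposition}

Proposition \ref{P:profile} is split into lemmas below, and Proposition \ref{P:liouville} is established in \S\ref{S:liouville}.

\begin{proof}[Proof of Theorem \ref{T:main} and Corollary \ref{C:main}]
A time translation only changes the points $\mathbf a_k$. So it suffices to prove (1) at $t=0$, where it follows from Propositions \ref{P:profile} and \ref{P:liouville}. The solution $u$ is smooth (see \S\ref{S:review}), so (2) follows from (1) and Proposition \ref{P:decay}. A family as in (3) would give $\|u(t)\|_{L^2(x<\beta t)}\to0$ for small $\beta>0$, contrary to (2).

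In the first part of the corollary, the mass in $x<\beta t$ converges to $\sum M(Q_{c_k})-\sum M(Q_{c_k^+})$. This limit is positive by (2), and $M(Q_c)=c^{2-d/2}M(Q)$. The second part is (1), applied to the solution $u(-\bx,-t)$.
\end{proof}

\subsection{Outline of proof of Proposition \ref{P:profile}}

Throughout this proof $t\leq0$. Set
$$
\bz_k(t)=\mathbf a_k+c_kt\,\bi,\qquad R_k=Q_{c_k}(\,\cdot-\bz_k),\qquad R=\sum_kR_k,\qquad w=u-R,
$$
and let $w_k(\bx,t)=w(\bx+\bz_k(t),t)$. The remainder satisfies
\begin{equation}\label{E:w}
\partial_tw+\partial_x\Big(\Delta w+2Rw+w^2+2\sum_{i<k}R_iR_k\Big)=0 .
\end{equation}
Let $\gamma=\sqrt{c_1}/4$ and $\rho(\bx)=e^{-\gamma|\bx|}$. To the $k$th wave we attach two rates,
$$
\lambda_k=\sup\{\lambda\in\R:\ e^{-\lambda t}\rho\,w_k\in L^2_{t<0}L^2_{\bx}\},\qquad \sigma_k=\sqrt{c_{k-1}}\,(c_k-c_{k-1}),
$$
with $\sigma_1=+\infty$. The first measures the remainder near this wave. The second measures the tail of its slower neighbor. Define
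$$
\mu=\min_k\min(\lambda_k,\sigma_k),\qquad j=\max\{k:\ \min(\lambda_k,\sigma_k)=\mu\}.
$$
We have $\mu<\infty$ because $N\geq2$, and $\mu>0$ by \eqref{E:valet} below. The scaling $u\mapsto c^{-1}u(c^{-1/2}\bx,c^{-3/2}t)$ divides all speeds by $c$ and all rates by $c^{3/2}$. So we may assume that $c_j=1$. If $j\geq2$, we put $\kappa=\sqrt{c_{j-1}}$, and then $\sigma_j=\kappa(1-\kappa^2)$.

We work in the frame of the $j$th wave. With $v=w_j$ and $R_k^\sharp=R_k(\,\cdot+\bz_j)$, equation \eqref{E:w} becomes
\begin{equation}\label{E:v}
\partial_tv+\partial_x(\Delta v-v+2Qv)=-\partial_x(h+2S),
\end{equation}
where $S=QR_{j-1}^\sharp$ (with $S=0$ if $j=1$) and
$$
h=v^2+2\sum_{k\neq j}R_k^\sharp v+2\sum_{\substack{i<k\\(i,k)\neq(j-1,j)}}R_i^\sharp R_k^\sharp .
$$

\begin{lemma}[size of the forcing terms]\label{L:forcing}
There is $b\in(0,\gamma]$ with the following properties.
\begin{enumerate}
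\item For $0\leq a\leq b$, we have $\|v(t)\|_{X_a}\lesssim e^{3\mu t/4}$.
\item For each $a\in(0,b]$ there is $\epsilon>0$ such that $e^{-(\mu+\epsilon)t}h\in L^2_{t<0}X_a$.
\item If $j\geq2$ and $0\leq a\leq b$, then $\|S(t)\|_{X_a}\lesssim e^{\sigma_jt}$. Moreover, there is $q>0$ such that, with $g(t)=q|t|^{-(d-1)/2}e^{\sigma_jt}$,
$$
S(t)/g(t)\to Qe^{\kappa x}\quad\text{in }X_a\text{ as }t\to-\infty .
$$
\end{enumerate}
\end{lemma}

The proof is in \S\ref{S:forcing}. The choice of $j$ is made for the sake of (2). The slower waves lie to the right, where the weight $e^{-ax}$ is small, and the faster waves have rates strictly larger than $\mu$.

Fix a smooth $\chi(t)$ with $0\leq\chi\leq1$, $\chi=1$ for $t\leq-2$ and $\chi=0$ for $t\geq-1$. For a function $f$ of time, write
$$
\hat f(\lambda)=\int e^{-\lambda t}\chi(t)f(t)\,dt .
$$

\begin{lemma}[the slowest rate comes from a tail]\label{L:rate}
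We have $\sigma_j=\mu$. In particular, $j\geq2$.
\end{lemma}

\begin{lemma}[convergence]\label{L:convergence}
As the real number $\lambda$ increases to $\mu$, we have $\rho\,\hat v(\lambda)/\hat g(\lambda)\to\rho A$ in $L^2$. The function $A$ solves \eqref{E:A} and belongs to $X_0\cap X_{b'}$ for some $b'>0$.
\end{lemma}

Both lemmas are derived in \S\ref{S:convergence} from the resolvent estimates of \S\ref{S:resolvent}. Lemma \ref{L:convergence} contains Proposition \ref{P:profile}.

\subsection{Notational conventions}
The Fourier variable dual to $(x,y)$ is $(\xi,\eta)$, and $\la\xi\ra=(1+\xi^2)^{1/2}$. Implicit constants may depend on $u$ and on parameters already fixed, but not on $t$. In \S\ref{S:review} and \S\ref{S:resolvent}--\S\ref{S:liouville} functions may be complex valued.

We use two standard forms of the Paley-Wiener theorem. First, let $f$ take values in a Hilbert space and be supported in $t\leq0$. Then $e^{-\lambda_0t}f\in L^2_t$ if and only if its Laplace transform is holomorphic in $\re\lambda<\lambda_0$ with uniformly bounded $L^2$ norms on vertical lines. Second, if a Fourier multiplier extends to a bounded holomorphic function on a strip or tube, then it preserves the corresponding exponential decay, and the contour of integration may be shifted there.

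\section{Review of known estimates}\label{S:review}

The ground state satisfies \cite{GNN}
\begin{equation}\label{E:Q}
|\partial^\alpha Q(\bx)|\lesssim e^{-|\bx|},\qquad Q(\bx)=(q_0+o(1))\,|\bx|^{-(d-1)/2}e^{-|\bx|}\quad\text{as }|\bx|\to\infty,
\end{equation}
with $q_0>0$. Let $\mathcal L=I-\Delta-2Q$. Since $d\leq3$, the nonlinearity is $L^2$-subcritical, and the following holds \cite{We,Kw}. If $f\in H^1$ and $\la f,Q\ra=0$, then $\la\mathcal Lf,f\ra\geq0$, with equality only for $f\in\operatorname{span}\{\nabla Q\}=\ker\mathcal L$.

Valet's theorem \cite{Va} is stated for $t\to+\infty$, and we apply it to $u(-\bx,-t)$. Besides existence and uniqueness, it asserts that the solution is smooth and that the convergence in \eqref{E:ingoing} is exponential in each $H^s$. By global well-posedness, $u\in C(\R;H^s)$ for all $s$. In particular, there is $\theta>0$ such that
\begin{equation}\label{E:valet}
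\|w(t)\|_{L^2}+\|w(t)\|_{L^\infty}\lesssim e^{\theta t},\qquad t\leq0 .
\end{equation}
Decreasing $\theta$, we assume that $\theta\leq\mu$.

For a smooth weight $\psi(x,t)$, bounded with bounded derivatives, Kato's identity reads
\begin{equation}\label{E:kato}
\frac d{dt}\int\psi u^2=\int(\psi_t+\psi_{xxx})u^2-\int\psi_x\big(3u_x^2+|\nabla_yu|^2\big)+\frac43\int\psi_xu^3 .
\end{equation}

\begin{lemma}[no unstable eigenvalues]\label{L:eigen}
If $\re\lambda>0$, $f\in H^4$ and $\partial_x\mathcal Lf=\lambda f$, then $f=0$.
\end{lemma}

\begin{proof}
Since $\mathcal LQ_x=0$, pairing the equation with $Q$ gives $\la f,Q\ra=0$. Pairing it with $\mathcal Lf$ gives $(\re\lambda)\la\mathcal Lf,f\ra=0$. Hence $f\in\ker\mathcal L$, and so $\lambda f=0$.
\end{proof}

\section{Monotonicity and exponential decay on the left}\label{S:monotonicity}

\begin{proof}[Proof of Proposition \ref{P:decay}]
Let $\ell=2/\sqrt\beta$ and $\psi(x)=\frac2\pi\arctan(e^{-x/\ell})$. Then $\psi'=-(\pi\ell)^{-1}\operatorname{sech}(x/\ell)$, so $|\psi''|\leq\ell^{-1}|\psi'|$ and $|\psi'''|\leq\frac\beta4|\psi'|$. For $r>0$ set
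$$
I_r(t)=\int\psi\big(x+r-\tfrac\beta2t\big)\,u^2(\bx,t)\,d\bx .
$$
By \eqref{E:kato},
\begin{equation}\label{E:I}
I_r'\geq\int|\psi'|\Big(\frac\beta4u^2+|\nabla u|^2\Big)-\frac43\int|\psi'||u|^3 .
\end{equation}
Let $E_t=\{x<\beta t-r_0\}$. By the hypothesis and the continuity of $u$ in $L^2$, the quantity $\sup_{t\geq0}\|u(t)\|_{L^2(E_t)}$ tends to $0$ as $r_0\to\infty$. Since $H^1\subset L^4$,
$$
\int_{E_t}|\psi'||u|^3\leq\|u\|_{L^2(E_t)}\big\||\psi'|^{1/2}u\big\|_{L^4}^2\lesssim\|u\|_{L^2(E_t)}\int|\psi'|\big(u^2+|\nabla u|^2\big).
$$
We fix $r_0$, independent of $r$, so large that this part of the cubic term is absorbed in \eqref{E:I}. Outside $E_t$ we have $|\psi'|\lesssim e^{-(r+\beta t/2)/\ell}$, and $u$ is bounded in $L^3$ by the conservation laws. Hence $I_r'(t)\geq-Ce^{-(r+\beta t/2)/\ell}$.

The hypothesis also gives $I_r(t)\to0$ as $t\to+\infty$. Integrating over $(0,\infty)$, we obtain
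$$
\int_{x<-r}u^2(\bx,0)\,d\bx\leq2I_r(0)\lesssim e^{-r/\ell}.
$$
Thus $u(0)\in X_b$ for $0<b<1/(2\ell)$.
\end{proof}

Decay on the left persists backward in time.

\begin{lemma}\label{L:backward}
Under the hypotheses of Proposition \ref{P:profile}, we have $\|u(t)\|_{X_{b_0}}\lesssim e^{C|t|}$ for $t\leq0$ and some $C$.
\end{lemma}

\begin{proof}
The weights $\psi_n=(e^{2b_0x}+n^{-1})^{-1}$ are bounded and decreasing. They satisfy $|\psi_n'|+|\psi_n'''|\lesssim\psi_n$ uniformly in $n$. By \eqref{E:valet}, $u$ is bounded for $t\leq0$. So \eqref{E:kato} gives $\frac d{dt}\int\psi_nu^2\geq-C\int\psi_nu^2$. Apply Gronwall's inequality on $[t,0]$ and let $n\to\infty$.
\end{proof}

\section{The forcing terms in the frame of the $j$th wave}\label{S:forcing}

We prove Lemma \ref{L:forcing}. For $i<k$, let $\sigma_{ik}=\sqrt{c_i}\,(c_k-c_i)$, and let $\delta=\min_{i<k}(\sqrt{c_k}-\sqrt{c_i})$. By \eqref{E:Q} and the triangle inequality,
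\begin{equation}\label{E:interaction}
|R_iR_k|+|\partial_x(R_iR_k)|\lesssim e^{\sigma_{ik}t}\,e^{-\delta|\bx-\bz_k(t)|}.
\end{equation}
Note that $\sigma_{k-1,k}=\sigma_k\geq\mu$, and that $\sigma_{ik}>\sigma_{i+1}\geq\mu$ when $k>i+1$. Since $u(0)\in L^2$, we may decrease $b_0$ and assume that $b_0\leq\min(\gamma,\delta/2)$.

\smallskip
\emph{Proof of (1).} By \eqref{E:w},
$$
\frac d{dt}\|w\|_{L^2}^2=-2\int R_xw^2-4\sum_{i<k}\int w\,\partial_x(R_iR_k)\lesssim\sum_k\|\rho w_k\|_{L^2}^2+e^{\mu t}\|w\|_{L^2}.
$$
Let $0<\lambda<\mu$ and $m(t)=\sup_{t'\leq t}\|w(t')\|_{L^2}$. Integrating from $-\infty$ and using $\lambda<\lambda_k$, we get $m(t)^2\lesssim e^{2\lambda t}+e^{\mu t}m(t)$. Hence $\|v(t)\|_{X_0}\lesssim e^{\lambda t}$ for every $\lambda<\mu$.

By Lemma \ref{L:backward} and \eqref{E:Q}, we also have $\|v(t)\|_{X_{b_0}}\lesssim e^{C|t|}$. H\"older's inequality gives $\|v\|_{X_a}\leq\|v\|_{X_0}^{1-a/b_0}\|v\|_{X_{b_0}}^{a/b_0}$. So, if $b\in(0,b_0]$ is small enough,
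\begin{equation}\label{E:vXa}
\|v(t)\|_{X_a}\lesssim e^{(\mu-\theta/4)t},\qquad0\leq a\leq b .
\end{equation}
This proves (1), since $\theta\leq\mu$.

\smallskip
\emph{Proof of (2).} By \eqref{E:valet} and \eqref{E:vXa}, $\|v^2\|_{X_a}\lesssim e^{(\mu+3\theta/4)t}$. For any function $f$,
$$
\|f(\,\cdot+\bz_j-\bz_k)\|_{X_a}\lesssim e^{a(c_j-c_k)t}\|f\|_{X_a}.
$$
Combining this with \eqref{E:Q} and \eqref{E:interaction}, we find
\begin{equation}\label{E:rates}
\|R_k^\sharp v\|_{X_a}\lesssim e^{a(c_j-c_k)t}\|\rho w_k\|_{L^2},\qquad
\|R_i^\sharp R_k^\sharp\|_{X_a}\lesssim e^{(\sigma_{ik}+a(c_j-c_k))t}.
\end{equation}
It remains to check that the rates $\lambda_k+a(c_j-c_k)$ and $\sigma_{ik}+a(c_j-c_k)$ occurring in $h$ exceed $\mu$.
\begin{itemize}
\item If $k<j$, this holds because $a>0$ and $\lambda_k,\sigma_{ik}\geq\mu$.
\item If $k=j$, only the products with $i<j-1$ occur, and for these $\sigma_{ij}>\mu$.
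\item If $k>j$, then $\lambda_k>\mu$ and $\sigma_{ik}>\mu$ by the choice of $j$. So the claim holds for all $a\leq b$ after we decrease $b$.
\end{itemize}

\smallskip
\emph{Proof of (3).} The bound on $S$ is the case $(i,k)=(j-1,j)$ of \eqref{E:rates}. The center of $R_{j-1}^\sharp$ is $\mathbf a_{j-1}-\mathbf a_j+(1-\kappa^2)|t|\,\bi$. For fixed $\bx$, the distance from $\bx$ to this center is $(1-\kappa^2)|t|-x+\text{const}+o(1)$. By \eqref{E:Q}, there is $q>0$ such that $R_{j-1}^\sharp/g\to e^{\kappa x}$ pointwise. Also $R_{j-1}^\sharp/g\lesssim(1+|\bx|)e^{\kappa|\bx|}$ for $t\leq-1$. Since $a<\delta\leq1-\kappa$, dominated convergence applies. \qed

\section{Resolvent estimates for functions that decay on the left}\label{S:resolvent}

Let $b\leq\gamma\leq\frac14$ be as in Lemma \ref{L:forcing}, and set
$$
\Sigma=\{\lambda\in\mathbb C:\ \mu/2<\re\lambda<2\mu\},\qquad P_\lambda=\lambda+\partial_x(\Delta-1).
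$$
The operator $e^{-ax}P_\lambda e^{ax}$ is the Fourier multiplier with symbol
$$
p_a=\lambda+(a+i\xi)\big((a+i\xi)^2-|\eta|^2-1\big).
$$
Its real and imaginary parts are
\begin{align*}
\re p_a&=\re\lambda-a(1-a^2+3\xi^2+|\eta|^2),\\
\im p_a&=\im\lambda-\xi(1-3a^2+\xi^2+|\eta|^2).
\end{align*}
The term $a(3\xi^2+|\eta|^2)$ is the quadratic form in \eqref{E:kato}. It is how spatial decay controls high frequencies here, just as the virial identity does in \cite{FHRY}.

\begin{lemma}[symbol bounds]\label{L:symbol}
The following hold uniformly for $\lambda\in\overline\Sigma$.
\begin{enumerate}
\item $\sup_\xi\la\xi\ra/|p_b|\to0$ as $|\im\lambda|+|\eta|\to\infty$.
\item If $|\im\lambda|\leq T$, then $|p_0|\gtrsim_T1+|\xi|(1+\xi^2+|\eta|^2)$.
\item Given $T$ and $K$, there is $b'\in(0,b]$ such that $|p_a|\gtrsim_T\la\xi\ra^3$ whenever $0\leq a\leq b'$, $|\im\lambda|\leq T$ and $|\eta|\leq K$.
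\end{enumerate}
\end{lemma}

\begin{proof}
Let $n\geq1$ with $bn^2\geq4\mu$. If $\xi^2+|\eta|^2\geq n^2$, then $|\re p_b|\geq\frac b2(\xi^2+|\eta|^2)$, so $\la\xi\ra/|p_b|\lesssim1/(bn)$. Otherwise $|\eta|\leq n$ and $|\im p_b|\geq|\im\lambda|-n(1+n^2)$. This gives (1). For (2), combine $|p_0|\geq\mu/2$ with $|p_0|\geq|\xi|(1+\xi^2+|\eta|^2)-T$. Finally, (3) follows from (2) and the bound $|p_a-p_0|\lesssim_Ka\la\xi\ra^2$.
\end{proof}

Let $Y_a$ be the space with norm $\|(1-\partial_x^2)^{-1/2}(e^{-ax}f)\|_{L^2}$. Both the identity and $\partial_x$ map $X_a$ boundedly into $Y_a$. Let $\Pi_K$ be the projection onto $|\eta|\leq K$, which commutes with $e^{ax}$. Set
$$
\mathcal R_a(\lambda)=e^{ax}\,p_a^{-1}\,e^{-ax}.
$$
On any set of frequencies $\eta$ where $\la\xi\ra/|p_a|$ is bounded, $\mathcal R_a$ maps $Y_a$ into $X_a$ and inverts $P_\lambda$ on $X_a$. For large finite $K$, with $b'=b'(K)$ from Lemma \ref{L:symbol}(3) and $T$ as chosen below, define
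$$
\mathcal G_K=\mathcal R_{b'}\Pi_K+\mathcal R_b(I-\Pi_K).
$$
We also put $\mathcal G_0=\mathcal R_b$ and $\mathcal G_\infty=\mathcal R_0$. In each of the three cases, define the operator
$$
\mathcal B_K(\lambda)\phi=2\rho\,\mathcal G_K(\lambda)\,\partial_x(Q\rho^{-1}\phi),\qquad\phi\in L^2 .
$$
For $0\leq a\leq b$, multiplication by $Q\rho^{-1}$ maps $L^2$ into $X_a$, and multiplication by $\rho$ maps $X_a$ into $L^2$.

\begin{lemma}[invertibility]\label{L:invert}
There are $T>1$ and $K_*>0$ such that, with
$$
\Sigma_{\rm hi}=\Sigma\cap\{|\im\lambda|>T-1\},\qquad\Sigma_{\rm lo}=\Sigma\cap\{|\im\lambda|<T\},
$$
the following hold.
\begin{enumerate}
\item On $\Sigma_{\rm hi}$, the operators $\rho\,\mathcal G_0:Y_b\to L^2$ and $(I+\mathcal B_0)^{-1}:L^2\to L^2$ are holomorphic and uniformly bounded in $\lambda$.
\item For each finite $K\geq K_*$, the same is true on $\Sigma_{\rm lo}$ of $\rho\,\mathcal G_K:Y_{b'}\cap Y_b\to L^2$ and $(I+\mathcal B_K)^{-1}$.
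\item If $F\in X_0\cap X_b$ and $\lambda\in\Sigma_{\rm lo}$, then $\mathcal R_{b'}\Pi_K\partial_xF=\mathcal R_0\Pi_K\partial_xF$, and
$$
\|\rho\,(\mathcal G_K-\mathcal G_\infty)\partial_xF\|_{L^2}\leq\omega(K)\big(\|F\|_{X_0}+\|F\|_{X_b}\big),
$$
where $\omega(K)\to0$ as $K\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:symbol}(1), we can choose $T$ so that $\rho\,\mathcal G_0$ is bounded and $\|\mathcal B_0\|\leq\frac12$ on $\Sigma_{\rm hi}$. This gives (1).

The first claim of (3) is a shift of contour in $\xi$, which Lemma \ref{L:symbol}(3) permits. It implies
$$
(\mathcal G_K-\mathcal G_\infty)\partial_xF=(\mathcal R_b-\mathcal R_0)(I-\Pi_K)\partial_xF .
$$
The estimate now follows from Lemma \ref{L:symbol}(1) and from the bound $|\xi|/|p_0|\lesssim K^{-2}$ for $|\eta|>K$.

We turn to (2). The claim about $\rho\,\mathcal G_K$ follows from parts (1) and (3) of Lemma \ref{L:symbol}. Let $\lambda\in\overline{\Sigma_{\rm lo}}$. By Lemma \ref{L:symbol}(2), $\mathcal R_0\partial_x$ maps $H^s$ into $H^{s+2}$. Hence $\mathcal B_\infty(\lambda)$ is compact, and it is norm continuous in $\lambda$.

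Suppose that $\phi+\mathcal B_\infty\phi=0$. Then $f=\rho^{-1}\phi$ satisfies $f=-2\mathcal R_0\partial_x(Qf)$. So $f\in H^4$ and $\lambda f=\partial_x\mathcal Lf$, and Lemma \ref{L:eigen} gives $f=0$. By the Fredholm alternative and the compactness of $\overline{\Sigma_{\rm lo}}$, the inverse $(I+\mathcal B_\infty)^{-1}$ exists and is uniformly bounded there. By (3), $\|\mathcal B_K-\mathcal B_\infty\|\lesssim\omega(K)$. So (2) holds when $K_*$ is large.
\end{proof}

\section{Convergence of the renormalized remainder}\label{S:convergence}

We prove Lemmas \ref{L:rate} and \ref{L:convergence}. Multiply \eqref{E:v} by $e^{-\lambda t}\chi(t)$ and integrate in time. For $\re\lambda<3\mu/4$, Lemma \ref{L:forcing} gives $\hat v(\lambda)\in X_0\cap X_b$ and
\begin{equation}\label{E:laplace}
P_\lambda\hat v+2\partial_x(Q\hat v)=\mathcal F-2\partial_x\hat S,\qquad
\mathcal F(\lambda)=\int e^{-\lambda t}\big(\chi'v-\chi\,\partial_xh\big)\,dt .
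\end{equation}
By Lemma \ref{L:forcing}(2), for each $a\in(0,b]$ there is $\epsilon>0$ such that $\mathcal F$ is holomorphic in $\re\lambda<\mu+\epsilon$, with values in $Y_a$ and with uniformly bounded $L^2$ norms on vertical lines.

Since $\hat v\in X_{b'}\cap X_b$, we have $\mathcal G_KP_\lambda\hat v=\hat v$. Applying $\rho\,\mathcal G_K$ to \eqref{E:laplace} therefore yields
\begin{equation}\label{E:representation}
\rho\,\hat v(\lambda)=\big(I+\mathcal B_K(\lambda)\big)^{-1}\rho\,\mathcal G_K(\lambda)\big(\mathcal F(\lambda)-2\partial_x\hat S(\lambda)\big).
\end{equation}
Here $K=0$ on $\Sigma_{\rm hi}$, while on $\Sigma_{\rm lo}$ we may take any finite $K\geq K_*$. We have derived \eqref{E:representation} for $\re\lambda<3\mu/4$. Both sides are holomorphic for $\re\lambda<\mu$, because $\lambda_j\geq\mu$ and $\sigma_j\geq\mu$. So it holds for $\mu/2<\re\lambda<\mu$.

\begin{proof}[Proof of Lemma \ref{L:rate}]
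Suppose that $\sigma_j>\mu$, and take $K=K_*$ on $\Sigma_{\rm lo}$. By Lemma \ref{L:forcing}, there is $\epsilon\in(0,\mu)$ such that $\mathcal F-2\partial_x\hat S$ is holomorphic in $\re\lambda<\mu+\epsilon$, with values in $Y_{b'}\cap Y_b$ and with uniformly bounded $L^2$ norms on vertical lines.

By Lemma \ref{L:invert}, formula \eqref{E:representation} extends $\rho\,\hat v$ holomorphically to $\re\lambda<\mu+\epsilon$, again with uniformly bounded $L^2$ norms on vertical lines. The extensions on $\Sigma_{\rm hi}$ and $\Sigma_{\rm lo}$ agree on their overlap, by analytic continuation. The Paley-Wiener theorem gives $e^{-(\mu+\epsilon)t}\rho v\in L^2_{t<0}L^2_\bx$, so $\lambda_j>\mu$. Then $\min(\lambda_j,\sigma_j)>\mu$, which contradicts the choice of $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:convergence}]
We now know that $\mu=\sigma_j=\kappa(1-\kappa^2)=\sigma$. Since $d\leq3$,
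$$
\hat g(\lambda)=q\int\chi(t)\,e^{(\sigma-\lambda)t}|t|^{-(d-1)/2}\,dt\to+\infty\quad\text{as }\lambda\nearrow\sigma .
$$
The quotient $\hat S(\lambda)/\hat g(\lambda)$ is the average of $S(t)/g(t)$ against a probability measure, and the mass this measure gives to any bounded interval tends to $0$. By Lemma \ref{L:forcing}(3), $\hat S(\lambda)/\hat g(\lambda)\to Qe^{\kappa x}$ in $X_a$ for $0\leq a\leq b$. Also $\mathcal F(\lambda)/\hat g(\lambda)\to0$ in $Y_a$ for each $a\in(0,b]$.

Fix a finite $K\geq K_*$, divide \eqref{E:representation} by $\hat g(\lambda)$, and let $\lambda\nearrow\sigma$. We find that $\rho\,\hat v/\hat g$ converges in $L^2$ to a limit $\rho A$ with
$$
\big(I+\mathcal B_K(\sigma)\big)\rho A=-2\rho\,\mathcal G_K(\sigma)\,\partial_x(Qe^{\kappa x}).
$$
In other words,
\begin{equation}\label{E:AK}
A=-\mathcal G_K(\sigma)\,\partial_xF,\qquad F=2Q(A+e^{\kappa x})\in X_0\cap X_b .
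\end{equation}
The limit $A$ does not depend on $K$, so \eqref{E:AK} holds for every finite $K\geq K_*$. Let $K\to\infty$ and use Lemma \ref{L:invert}(3). This gives $A=-\mathcal R_0(\sigma)\partial_xF$. Thus $A\in X_0$, and $A$ solves \eqref{E:A}.

Finally, take $K=K_*$ in \eqref{E:AK} and write $A=A_1+A_2$, where
$$
A_1=-\mathcal R_{b'}\Pi_K\partial_xF,\qquad A_2=-\mathcal R_b(I-\Pi_K)\partial_xF\in X_b .
$$
By Lemma \ref{L:invert}(3), $A_1\in X_0\cap X_{b'}$. Hence $A_2=A-A_1$ lies in $X_0\cap X_b\subset X_{b'}$, and so $A\in X_{b'}$.
\end{proof}

\section{Proof of the linear Liouville property}\label{S:liouville}

We prove Proposition \ref{P:liouville}. Suppose that $A\in X_0\cap X_{b'}$ solves \eqref{E:A}. We may assume that $b'<1$. Let $\nu=\sqrt{1-\kappa^2}$, so that $\sigma=\kappa\nu^2$. For $\zeta=(\zeta_1,\zeta')\in\mathbb C\times\mathbb C^{d-1}$, write $\zeta\cdot\zeta=\sum_l\zeta_l^2$ and
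$$
\widetilde f(\zeta)=\int e^{\zeta\cdot\bx}f(\bx)\,d\bx .
$$
The set of $\mathbf p\in\R^d$ with $e^{\mathbf p\cdot\bx}f\in L^2$ is convex, and $\widetilde f$ is holomorphic when $\re\zeta$ lies in its interior. Wherever $\widetilde A$ and $\widetilde F$ are both defined, \eqref{E:A} gives
\begin{equation}\label{E:transform}
\big(\sigma+\zeta_1(1-\zeta\cdot\zeta)\big)\,\widetilde A(\zeta)=\zeta_1\widetilde F(\zeta).
\end{equation}

\subsection{Transverse decay of $A$}
Let $k\in\R^{d-1}$ with $|k|<\nu$. Then $\kappa^2+|k|^2<1$, so $e^{k\cdot y}F\in L^2$ by \eqref{E:Q}. For $\zeta=(i\xi,k+i\eta)$ with $\xi\neq0$, we have
$$
\re\Big(\frac\sigma{\zeta_1}+1-\zeta\cdot\zeta\Big)=1+\xi^2+|\eta|^2-|k|^2\geq\kappa^2 .
$$
So the Fourier multiplier taking $F$ to $A$ extends to a bounded function that is holomorphic in $\zeta'$ for $|\re\zeta'|<\nu$. Therefore
\begin{equation}\label{E:transverse}
e^{k\cdot y}A\in L^2\qquad\text{for }|k|<\nu .
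\end{equation}

\subsection{The scattering amplitude}
Define the open set
$$
\Omega=\big\{(a,k)\in\R\times\R^{d-1}:\ a^2+(|k|-\nu)_+^2<1,\ \ (a+\kappa)^2+|k|^2<4\big\}
$$
and the functions
$$
D(\zeta)=1-(\zeta+\kappa\bi)\cdot(\zeta+\kappa\bi),\qquad G(\zeta)=D(\zeta)\,\widetilde{QA}(\zeta)+\widetilde{Q^2}(\zeta+\kappa\bi).
$$
By \eqref{E:Q}, \eqref{E:transverse} and the Cauchy-Schwarz inequality, $G$ is holomorphic for $\re\zeta\in\Omega$. The equation for $Q$ gives $(1-\zeta\cdot\zeta)\widetilde Q=\widetilde{Q^2}$ for $|\re\zeta|<1$. Hence
\begin{equation}\label{E:G}
G=\tfrac12D\,\widetilde F\qquad\text{when }\re\zeta=(-s,0),\quad0<s<1 .
\end{equation}

For $z\in\mathbb C\setminus\{0\}$, set
$$
Z(z)=1-z^2+\frac\sigma z,\qquad\zeta_\pm(z)=\big(z,\pm\sqrt{Z(z)},0\big),
$$
where the last coordinate is omitted if $d=2$. At the points $\zeta_\pm(z)$, the factor on the left of \eqref{E:transform} vanishes. The function
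$$
\Phi(z)=G(\zeta_+(z))+G(\zeta_-(z))
$$
is even in the square root. It is therefore holomorphic on the open set
$$
\mathcal O=\{z\neq0:\ \re\zeta_\pm(z)\in\Omega\}.
$$

We now use the decay on the left. By \eqref{E:transverse}, the assumption $A\in X_{b'}$ and convexity, $\widetilde A$ is holomorphic near every $\zeta$ with $\re\zeta=(-s,0)$ and $0<s<b'$. For small $s>0$ we have $Z(-s)<0$, so that $\re\zeta_\pm(-s)=(-s,0)$. Then \eqref{E:transform} gives $\widetilde F(\zeta_\pm(-s))=0$. By \eqref{E:G},
\begin{equation}\label{E:vanish}
\Phi(-s)=0\qquad\text{for all small }s>0 .
\end{equation}

\subsection{Analytic continuation}
Let $r=\nu/\sqrt2$, and consider the connected set
$$
\Gamma=[-r,0)\cup\{z:\ |z|=r,\ \re z\leq0\}.
$$
We claim that $\Gamma\subset\mathcal O$. For $z\in\Gamma$, write $a=\re z$ and $k=|\re\sqrt{Z(z)}|$. Note that $|a+\kappa|\leq1$.

On the segment, $Z$ is real and $Z<1-a^2$. So $a^2+k^2<1$, and both conditions defining $\Omega$ hold.

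On the half circle, $|\sigma/z|=\sqrt2\,\kappa\nu$ and $\re(\sigma/z)\leq0$. Hence
$$
k^2=\frac{|Z|+\re Z}2\leq1+\frac{\nu^2}2+\frac{\kappa\nu}{\sqrt2}\leq1+\nu,
$$
where we used $\nu/2+\kappa/\sqrt2\leq\sqrt{3/4}$. Thus $k\leq1+\nu/2$. Since $0<\nu<1$, we obtain
$$
a^2+(k-\nu)_+^2\leq\frac{\nu^2}2+\Big(1-\frac\nu2\Big)^2=1-\nu+\frac34\nu^2<1,\qquad(a+\kappa)^2+k^2\leq3 .
$$
This proves the claim. By \eqref{E:vanish} and the identity theorem, $\Phi=0$ on $\Gamma$.

\subsection{The resonance}
Since $\zeta_\pm\cdot\zeta_\pm=1+\sigma/z$ and $\sigma=\kappa\nu^2$,
$$
D(\zeta_\pm(z))=-\frac\sigma z-2\kappa z-\kappa^2=-\frac\kappa z\,\big(2z^2+\kappa z+\nu^2\big).
$$
The roots of the quadratic have product $r^2$ and negative sum. If they are not real, they lie on the half circle. If they are real, one of them lies in $[-r,0)$. In either case there is $z_*\in\Gamma$ with $D(\zeta_\pm(z_*))=0$.

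The points $\omega_\pm=\zeta_\pm(z_*)+\kappa\bi$ satisfy $\omega_\pm\cdot\omega_\pm=1$ and $|\re\omega_\pm|<2$. The mean of $e^{\omega\cdot\bx}$ over a sphere centered at the origin depends on $\omega$ only through $\omega\cdot\omega$. Since $Q$ is radial, it follows that $\widetilde{Q^2}(\omega_\pm)=\widetilde{Q^2}(\bi)$. Therefore
$$
\Phi(z_*)=2\int e^xQ^2(\bx)\,d\bx>0 .
$$
This contradicts the vanishing of $\Phi$ on $\Gamma$, and Proposition \ref{P:liouville} is proved. \qed

\end{document}
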